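\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rank}{\operatorname{rank}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title{Supercritical Orbits and Densities of Bernoulli Convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bernoulli convolution with parameter $\beta\in(1,2)$ comes from a two-valued map of slope $\beta$. Bandt proved that a finite orbit can meet the overlap region of this map only if $\beta$ is a weak Perron number, and conjectured that all other parameters have a bounded density.

We show that such an orbit requires a Perron number. The same is true for every orbit, finite or not, which grows at a supercritical rate. For every non-Perron parameter, in particular for every transcendental one, each interval $I$ has measure $O(|I|^{1-\varepsilon})$.

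Near $\beta=1$ we obtain continuous densities, for algebraic parameters under a condition weaker in form than the known conditions for absolute continuity. If Lehmer's conjecture holds, the density is continuous for all $\beta$ in an interval $(1,\beta_0)$. The main tool is a reverse Minkowski inequality applied to lattices of polynomials.
\end{abstract}

\section{Introduction}
We are concerned with two linked questions: how fast an orbit of a two-valued map can branch, and how much mass the associated self-similar measure can put on a small interval. Let $1<\beta<2$ and $t=1/\beta$. The branches
\[ g_0(x)=\beta x \ \mbox{ on } [0,t],\qquad g_1(x)=\beta x+1-\beta \ \mbox{ on } [1-t,1] \]
are both defined on the \emph{overlap region} $D=[1-t,t]$. The \emph{orbit} of $x$ is the set of all points reached from $x$ by repeated application of the branches. Let $f_i=g_i^{-1}$, and $f_w=f_{w_1}\cdots f_{w_n}$ for a 01-word $w$. Counted with multiplicity, $x$ has
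\[ \gamma^n(x)=\#\{w\in\{0,1\}^n\,|\,x\in f_w[0,1]\} \]
successors in generation $n$. The \emph{Bernoulli convolution} $\nu$ is the law of $(1-t)\sum_{k\ge0}w_kt^k$, where the $w_k\in\{0,1\}$ are independent fair digits.

The mean of $\gamma^n$ over $[0,1]$ is $(2t)^n$, and
\begin{equation}\label{count}
\nu[x-t^n,x+t^n]\ge 2^{-n}\gamma^n(x).
\end{equation}
An orbit is \emph{supercritical} if $\limsup\gamma^n(x)^{1/n}>2t$. By \eqref{count}, one such orbit rules out a bounded density.

An algebraic integer $\beta>1$ is a \emph{Perron number} if its other conjugates have modulus less than $\beta$, and a \emph{weak Perron number} if they have modulus at most $\beta$. Bandt \cite[Section 6]{Ba} proved that a finite orbit can meet $D$ only when $\beta$ is weak Perron, and left open whether $\beta$ must be Perron. Extending work of Feng and Wang \cite{FW}, he found supercritical orbits at common fixed points of several maps $f_w$, that is, at intersections of periodic address curves \cite[Section 10]{Ba}. He conjectured that $\nu$ has a bounded density unless $\beta$ is weak Perron, and that such intersections are behind every failure of boundedness.

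Erd\H os \cite{E} showed that $\nu$ is singular for Pisot numbers, and singular non-Pisot examples were recently announced in \cite{O2}. Solomyak \cite{So} proved absolute continuity for almost all $\beta$. Varj\'u \cite{Va2}, building on work with Breuillard \cite{BV1}, proved $\dim\nu=1$ for transcendental $\beta$. Hare and Sidorov \cite{HS} did so when $[\QQ(\beta):\QQ(\beta^k)]=k$ for some $k\ge2$. The exact overlaps conjecture on the line has now been proved by OpenAI \cite{O1} and by Kittle and Kogler \cite{KK2}. These dimension theorems describe $\nu$-typical points, and do not exclude supercritical orbits. A bound for all intervals is due to Shmerkin \cite{Sh}, who proved $\nu(I)=O(|I|^{1-\varepsilon})$ under exponential separation. This covers algebraic parameters without exact overlaps, and all parameters outside a set of dimension zero.

Our first result answers Bandt's question.

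\begin{Theorem}[Finite orbits]\label{finite}\hfill\\
If some point of $D$ has a finite orbit, then $\beta$ is a Perron number.
\end{Theorem}

The second result needs neither finiteness nor separation. The numbers $\gamma_n=\max_x\gamma^n(x)$ are submultiplicative, so the maximal growth factor $\lambda_{\max}=\lim\gamma_n^{1/n}=\inf\gamma_n^{1/n}$ exists. Let $N_n$ be the largest number of words of length $n$ which define the same map $f_w$.

\begin{Theorem}[Supercritical growth]\label{main}\hfill
\begin{enumerate}
\item[(i)] If $\beta\in(1,2)$ is not a Perron number, then for each $\varepsilon>0$ there is a constant $C$ with
\[ \nu(I)\le C\,|I|^{1-\varepsilon}\quad\mbox{ for all intervals } I. \]
\item[(ii)] For every $\beta\in(1,2)$ we have $\lambda_{\max}=\max\{2t,\ \sup_n N_n^{1/n}\}$. Unless $\beta$ is a Perron number, $\lambda_{\max}=2t$.
\end{enumerate}
\end{Theorem}

Thus for every non-Perron parameter all $L^q$ dimensions with $q>1$ equal one, and no point has lower local dimension below one. For transcendental $\beta$ this strengthens Varj\'u's theorem. Together with Shmerkin's theorem it settles the $L^q$ form of the exact overlaps conjecture \cite[Section 1.3]{Sh2} for unbiased Bernoulli convolutions. By (ii), whenever some orbit is supercritical, there are more than $(2t)^n$ words of some length $n$ with the same map. Their common fixed point is a supercritical intersection of periodic address curves. So both of the above conjectures of Bandt hold on the level of exponents, in the whole parameter range.

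Near $\beta=1$ we can remove the $\varepsilon$. The \emph{Mahler measure} of a polynomial $a\prod(x-z_i)$ is $M=|a|\prod\max\{1,|z_i|\}$. That of an algebraic number is the measure of its minimal polynomial over $\ZZ$. Lehmer's conjecture says that there is an $M>1$ such that no algebraic number has Mahler measure strictly between $1$ and $M$.

\begin{Theorem}[Continuous densities]\label{cont}\hfill\\
In each of the following cases $\nu$ has an integrable Fourier transform, and hence a continuous density.
\begin{enumerate}
\item[(i)] $\beta$ is algebraic with Mahler measure $M$, and for a certain absolute constant $c_0>0$,
\[ \log\beta\le c_0\,\frac{\min\{1,\log M\}}{\log(2+\log M)}\ . \]
\item[(ii)] For some $M>1$, the number $\beta$ lies outside the closure of the set of algebraic numbers with Mahler measure less than $M$, and $\beta<\beta_0(M)$. Here $\beta_0(M)>1$ depends only on $M$.
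\end{enumerate}
In particular, Lehmer's conjecture implies that $\nu$ has a continuous density for all $\beta$ in some interval $(1,\beta_0)$.
\end{Theorem}

Varj\'u \cite{Va1} proved absolute continuity for algebraic parameters close to 1 in terms of $M$. Kittle and Kogler \cite{KK1} weakened his condition to $1-t<c\min\{\log M,(\log\log M)^{-2}\}$. In \cite{KK3} they obtain a continuous density if
\[ 1-t\le\big(\min\{1,\log M\}/(1+d+\log M)\big)^3, \]
where $d$ is the degree. Part (i) gives continuity with no dependence on the degree, and with the first power of $\log\log M$. We do not compute $c_0$, so the explicit examples of \cite{KK3} are not superseded. From Lehmer's conjecture it was known that $\dim\nu=1$ near $\beta=1$ \cite{BV1}.

We do not prove Bandt's boundedness conjecture in full. For instance, our results do not decide whether $\nu$ has a density for $\beta=3/2$.

Theorem \ref{finite} is proved in Section 2. Section 3 contains the main new tool, Proposition \ref{dense}: up to a small exponential factor, the short integer polynomials which nearly vanish at a given point are accounted for by the multiples of one polynomial. In Sections 4 and 5 we combine this with Shmerkin's flattening theorem to prove Theorem \ref{main}. Section 6 deals with densities.

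\section{Finite orbits require Perron slope}
{\it Proof of Theorem \ref{finite}. } Let $y\in D$ have a finite orbit, and let $X$ be this orbit together with $0$ and $1$. The points of $X$ cut $[0,1]$ into closed cells. Each cell lies on one side of $y$, hence in the domain of a branch, and this branch maps it onto a union of cells. So the lengths of the cells form an eigenvector of a 01-matrix with eigenvalue $\beta$, and $\beta$ is an algebraic integer. Each point of $X$ leads to a cycle, so $X\subset\QQ(\beta)$.

Suppose that $\beta'\ne\beta$ is a conjugate with $|\beta'|\ge\beta$, and put $\zeta=\beta'/\beta$. Let $\varphi:[0,1]\to\mathbb C$ be affine on each cell, and equal on $X$ to the field embedding which sends $\beta$ to $\beta'$. Then $\varphi(g_i(x))=\beta'\varphi(x)+i(1-\beta')$ for $i\in\{0,1\}$ and $x\in X$ in the domain of $g_i$. So if $\varphi$ has slope $s$ on a cell in the domain of $g_i$, its mean slope on the image of the cell is $\zeta s$.

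Let $S$ be the largest modulus of a slope. We have $S>0$ since $\varphi(0)=0$ and $\varphi(1)=1$. Call an interval with endpoints in $X$ \emph{steep} if $\varphi$ is affine on it with a slope of modulus $S$. A mean of slopes can have modulus $\ge S$ only if they all coincide. Therefore a branch maps any steep interval in its domain onto a steep interval, multiplying the slope by $\zeta\neq1$ and the length by $\beta$.

Let $[a,b]$ be a longest steep interval. It lies in neither domain, so $a<1-t\le y\le t<b$. The steep interval $g_0[a,y]=[\beta a,\beta y]$ has a different slope, so it does not overlap $[a,b]$. As $\beta y>a$, we get $\beta a\ge b$. Hence $t<\beta(1-t)$, which means $\beta^2>\beta+1>2$.

On the other hand, $[\beta a,\beta y]$ lies in the domain of $g_1$. Its image is steep, so $\beta^2(y-a)\le b-a$. By symmetry, $\beta^2(b-y)\le b-a$. Adding these gives $\beta^2\le2$, a contradiction. \hfill$\Box$

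\section{Lattices of polynomials}
For a lattice $\Gamma$ in a Euclidean space, $\det\Gamma$ is the covolume in its span, with $\det\{0\}=1$, and $\varrho(\Gamma)=\sum_{y\in\Gamma}e^{-\pi|y|^2}$. A subgroup $U$ is primitive if it contains all points of $\Gamma$ in its span. In that case $\Gamma/U$ denotes the projection of $\Gamma$ orthogonal to $U$. We use three standard inequalities, see \cite{Gr} and \cite[Section 2]{RS2}:
\begin{align}
\det(U+U')\det(U\cap U')&\le\det U\det U' &&\mbox{for subgroups } U,U',\label{sub}\\
\varrho(\Gamma)&\le\varrho(U)\,\varrho(\Gamma/U) &&\mbox{for primitive } U,\label{split}\\
\textstyle\sum_{y\in\Gamma}e^{-\pi|y+x|^2}&\ge e^{-\pi|x|^2}\varrho(\Gamma) &&\mbox{for all } x.\label{pair}
\end{align}
The last one follows by pairing $y$ with $-y$.

We need the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS2} in a form without logarithmic loss. It follows from a theorem of Letwin, Reis and Rothvoss \cite[Theorem 1.2]{LRR}, applied to the Euclidean ball: \emph{if $\Gamma\subset\RR^n$ has rank $n$ and all its subgroups have determinant at least 1, then every point of $\RR^n$ is within $\sqrt{2en/\pi}$ of the dual lattice $\Gamma^*$.}

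\begin{Proposition}[Reverse Minkowski inequality]\label{rm}\hfill\\
If $\Gamma$ has rank $n$ and all its subgroups have determinant at least 1, then $\sum_{y\in\Gamma}e^{-\pi|y|^2/s^2}\le e^{6s^2n}$ for all $s>0$.
\end{Proposition}

{\it Proof. } The function $h(x)=\sum_{y\in\Gamma}e^{-\pi|y|^2/s^2}\cos2\pi\langle x,y\rangle$ is $\Gamma^*$-periodic with mean 1. Poisson summation and \eqref{pair} give $h(x)\ge h(0)e^{-\pi s^2|x|^2}$. By periodicity and the quoted theorem, $h\ge h(0)e^{-2es^2n}$ everywhere. Now take the mean. \hfill$\Box$\medskip

Let $L_\ell$ be the group of integer polynomials of degree less than $\ell$, and let $\|P\|$ be the Euclidean norm of the coefficients. We have $M(P)\le\|P\|\le2^{\deg P}M(P)$. If $\theta$ is algebraic of degree $d$, the usual resultant estimate gives
\begin{equation}\label{liou}
|P(\theta)|\ge\|P\|_1^{1-d}M(\theta)^{-\ell}\quad\mbox{ for } P\in L_\ell \mbox{ with } P(\theta)\ne0 ,
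\end{equation}
where $\|P\|_1$ is the sum of the moduli of the coefficients, cf.\ \cite{Ga}.

\begin{Proposition}[Multiples of a polynomial]\label{mult}\hfill\\
Let $H\ne0$ be an integer polynomial and $U\subset H\ZZ[x]$ a subgroup of rank $m$. For the norm $\|\cdot\|$ we have $\det U\ge M(H)^m$ and $\varrho(U)\le\varrho(M(H)\ZZ)^m$.
\end{Proposition}

{\it Proof. } Take a basis $HQ_1,\dots,HQ_m$ with strictly increasing degrees. The distance $b_i$ of $HQ_i$ from the span of its predecessors equals $\|HQ\|$ for a real polynomial $Q$ with the same leading coefficient as $Q_i$. So $b_i\ge M(H)M(Q)\ge M(H)$. Now $\det U=\prod b_i$, and $\varrho(U)\le\prod\varrho(b_i\ZZ)$ by \eqref{split}. \hfill$\Box$\medskip

Fix $\theta\in[\frac12,1)$. For $r>0$ consider the Euclidean norm
\[ \|P\|_r^2=\|P\|^2+P(\theta)^2/r^2 . \]
Short vectors for this norm are polynomials with small coefficients which nearly vanish at $\theta$.

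\begin{Proposition}[The dense sublattice]\label{dense}\hfill\\
For each $T\ge2$ there are primitive subgroups $V(\ell,r)\subset L_\ell$, increasing in $\ell$ and in $r$, with the following properties.
\begin{enumerate}
\item[(i)] For every $\sigma>0$, the quotient for the norm $\|\cdot\|_r$ satisfies
\[ \sum_{y\in L_\ell/V(\ell,r)}e^{-\pi\|y\|_r^2/\sigma^2}\le e^{6\sigma^2\ell/T^2}. \]
\item[(ii)] If $V(\ell,r)\ne\{0\}$ and $r\le e^{-R_0\ell}$, the greatest common divisor of the elements of $V(\ell,r)$ has a complex root within $e^{-\ell}$ of $\theta$. Here $R_0$ depends only on $T$ and continuously on $\theta$.
\end{enumerate}
\end{Proposition}

{\it Proof. } For a subgroup $U\subset\ZZ[x]$ of finite rank, put $\Phi_r(U)=T^{\rank U}/\det_rU$, where $\det_r$ refers to $\|\cdot\|_r$. Call $U$ \emph{$r$-dense} if $\Phi_r(U)\ge\Phi_r(U')$ for all subgroups $U'\subset U$. By \eqref{sub},
\begin{equation}\label{add}
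\Phi_r(W+U)\ge\Phi_r(W)\quad\mbox{ for every $W$ and every $r$-dense $U$.}
\end{equation}
The Jacobian of an injective linear map of norm at most 1 on a space is at most its Jacobian on any subspace. So such maps preserve density. In particular, if $U$ is $r$-dense, then $U$ is $r'$-dense for $r'\ge r$. Also $xU$ is $r$-dense, because $\|xP\|_r\le\|P\|_r$.

Only finitely many subgroups of $L_\ell$ have $\Phi_r\ge1$, so $\Phi_r$ has a maximum on the subgroups of $L_\ell$. Every maximizer is primitive and $r$-dense. By \eqref{add} there is a largest maximizer $V=V(\ell,r)$, and it contains all $r$-dense subgroups of $L_\ell$. This proves monotonicity in $\ell$ and $r$.

By maximality, a subgroup of rank $m$ of $L_\ell/V$ has determinant at least $T^m$. So (i) is Proposition \ref{rm} for the lattice $T^{-1}(L_\ell/V)$.

For (ii), let $H$ be the greatest common divisor, taken with coprime integer coefficients. By Gauss' lemma $V\subset H\ZZ[x]$. Since $\Phi_r(V)\ge1$ and $\|\cdot\|_r\ge\|\cdot\|$, Proposition \ref{mult} gives $M(H)\le T$. Now let
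\[ W=V+xV+\dots+x^{\ell-1}V\subset L_{2\ell-1}. \]
All summands are $r$-dense, so $\Phi_r(W)\ge1$ by \eqref{add}. Let $\kappa$ be the norm of the functional $P\mapsto P(\theta)$ on the real span of $W$, with respect to $\|\cdot\|$. Then
\[ T^{2\ell-1}\ge{\det}_rW=\det W\cdot(1+\kappa^2/r^2)^{1/2}\ge\kappa/r , \]
since the Gram determinant $(\det W)^2$ is a positive integer.

The span of $W$ contains $H$. Indeed, write $H=\sum B_iP_i$ with a basis $(P_i)$ of $V$ and $B_i\in\QQ[x]$. We can reduce the $B_i$ with $i\ge2$ modulo $P_1$, adjusting $B_1$, and then all $B_i$ have degree less than $\ell$. Therefore
\begin{equation}\label{small}
|H(\theta)|\le\kappa\|H\|\le rT^{2\ell-1}\cdot2^{\ell-1}T\le rT^{3\ell}.
\end{equation}

Put $d_0=(1-\theta)/2$. The roots of $H$ in the disc $|z-\theta|<d_0$ are nonzero and have modulus less than $(1+\theta)/2$. The product of $1/|z|$ over all roots with $0<|z|<1$ is at most $M(H)$. So the disc contains at most $k_0=\log T/\log\frac2{1+\theta}$ roots. If no root is within $e^{-\ell}$ of $\theta$, then $|H(\theta)|\ge d_0^\ell e^{-k_0\ell}$. This contradicts \eqref{small} when we take $R_0=1+k_0+\log(1/d_0)+3\log T$. \hfill$\Box$

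\section{Clusters of addresses}
We shall use only part of the digits. Let $A\subset\{0,1,2,\dots\}$ be a nonempty set with period $p$ and density $\delta$. Let $\mu=\mu_{\theta,A}$ be the law of $\sum_{k\in A}w_k\theta^k$. It is self-similar with ratio $\theta^p$. Let $\mathcal P_A$ be the set of nonzero polynomials with coefficients $0,\pm1$ and exponents in $A$.

Call a measure \emph{regular} if it satisfies the estimate of Theorem \ref{main}(i) for every $\varepsilon>0$. Regularity is preserved by dilation and by convolution with a probability measure.

For $q>1$ put $S(\mu,r)=\sum_{j\in\ZZ}\mu[jr,(j+1)r)^q$. Translating a measure, or changing $r$ by a bounded factor, changes $S$ by a bounded factor. The limit $\tau(q)=\lim_{r\to0}\log S(\mu,r)/\log r$ exists \cite{PS2} and is concave in $q$. Shmerkin's flattening theorem (\cite[Theorem 5.1]{Sh}, see also \cite[Section 3]{Sh2}) requires no separation, and can be stated as follows.

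\emph{Let $\tau$ be differentiable at $q$, and $\tau(q)<q-1$. For each $\sigma>0$ there is $\varepsilon>0$ such that, for all small $r$, we have $S(m*\mu,r)\le r^\varepsilon S(\mu,r)$ for every probability measure $m$ on $[0,1]$ which gives mass at most $r^\sigma$ to each interval of length $r$.}

The following consequence is essentially \cite[Proposition 5.2]{Sh}. We include the argument for the form we need.

\begin{Proposition}[Heavy intervals produce clusters]\label{cluster}\hfill\\
Let $\alpha_0<\alpha<1$, and suppose that $\mu(I)\ge|I|^{\alpha_0}$ for arbitrarily short intervals $I$. Then for each $R>0$ and all large multiples $\ell$ of $p$, there are at least $2^{\delta\ell}\theta^{\alpha\ell}$ choices of the digits $(w_k)_{k\in A,\,k<\ell}$ for which the sums $\sum w_k\theta^k$ lie in one interval of length $e^{-R\ell}$.
\end{Proposition}

{\it Proof. } Take $\alpha'\in(\alpha_0,\alpha)$. Since $\tau(q)\le q\alpha_0$, we can fix a large $q$ at which $\tau$ is differentiable and $\tau=\tau(q)<\alpha'(q-1)$. Put $h=\theta^\ell$ and $r=e^{-R\ell}$. Increasing $R$, we may assume $r\le h^2$.

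Let $\mu_\ell$ be the law of the sum over $k<\ell$. Then $\mu$ is the convolution of $\mu_\ell$ with the dilate of $\mu$ by $h$. Split $\RR$ into intervals $J$ of length $h$. Let $m_J$ be the normalized restriction of $\mu_\ell$ to $J$, rescaled to $[0,1]$. As $\mu$ has bounded support,
\[ S(\mu,r)\le C\sum_J\mu_\ell(J)^q\,S(m_J*\mu,r/h). \]
Suppose that all intervals of length $r$ have $\mu_\ell$-mass less than $h^\alpha$.

By convexity, $S(m_J*\mu,r/h)\le CS(\mu,r/h)$. So the $J$ with $\mu_\ell(J)\le h^{\alpha'}$ contribute at most $Ch^{\alpha'(q-1)}S(\mu,r/h)$.

For the other $J$, the measure $m_J$ gives mass at most $h^{\alpha-\alpha'}$ to intervals of length $r/h$, and $h^{\alpha-\alpha'}$ is a fixed positive power of $r/h$. By flattening, these $J$ contribute at most $C(r/h)^\varepsilon S(\mu_\ell,h)S(\mu,r/h)$. Moreover $S(\mu_\ell,h)\le CS(\mu,h)$.

Both contributions are at most $r^{\tau+\varepsilon'}$ for some fixed $\varepsilon'>0$ and all large $\ell$. This contradicts $S(\mu,r)=r^{\tau+o(1)}$. \hfill$\Box$\medskip

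{\bf The choice of digits.} For $\frac12\le\theta<2^{-1/2}$, let $A(\theta)$ consist of all $k\ge0$ if $\theta\le0.64$, and of all $k\not\equiv2 \bmod 3$ otherwise. In both cases $2^\delta\theta\ge1$. The device of omitting every third digit is due to Peres and Solomyak \cite{PS1}. The statement on positive zeros below is a form of their transversality condition.

\begin{Proposition}[A single smallest zero]\label{zero}\hfill\\
Let $j\in A(\theta)$, and let $f(z)=1+\sum_{k\ge1}a_kz^k$ with $a_k\in[-1,1]$, where $a_k=0$ unless $k+j\in A(\theta)$. If $f(\theta)=0$, then this zero is simple and $f$ has no other zero with $|z|\le\theta$.
\end{Proposition}

{\it Proof. } There are three patterns for the exponents: all $k$ with $\theta\le0.64$, and $k\not\equiv2$ or $k\not\equiv1\bmod3$ with $\theta<2^{-1/2}$.

\emph{Positive zeros.} The sum of $|4-k|\theta^k$ over the allowed $k\ge1$ increases with $\theta$. At the respective endpoints, summing the geometric series shows that it is less than $3.83$, $3.82$ and $2.78$. Hence $4f(x)-xf'(x)>0$ for $0<x\le\theta$. So $f(x)/x^4$ has negative derivative there.

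\emph{Negative zeros.} Suppose $f(-u)=0$ with $0<u\le\theta$. Then
\[ 0=\frac{uf(\theta)+\theta f(-u)}{\theta+u}=1+\sum_{k\ge1}a_kc_k,\qquad c_k=\frac{u\theta^k+\theta(-u)^k}{\theta+u}\ge0 . \]
This is impossible, since $\sum c_k=\frac{u\theta}{(1+u)(1-\theta)}\le\frac{\theta^2}{1-\theta^2}<1$.

\emph{Non-real zeros.} With such a zero, $f$ would have three zeros in $|z|\le\theta$. Jensen's formula and Parseval's identity on the circle $|z|^2=3/4$ then give
\[ \tfrac{27}{64}\,\theta^{-6}\le1+\sum_{k\ge1} a_k^2(3/4)^k . \]
For the first pattern, the left side exceeds 6 and the right side is at most 4. For the other two, the left side exceeds $27/8$ and the right side is at most $112/37<27/8$. \hfill$\Box$

\section{Supercritical growth requires Perron slope}
We now turn clusters into an exact overlap. Varj\'u \cite{Va2} also uses transversality to rule out transcendental parameters, together with the algebraic approximations of \cite{BV1}. Their role is taken here by Proposition \ref{dense}, which needs only exponentially small clusters and so fits Proposition \ref{cluster}.

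\begin{Proposition}[Irregularity forces an exact overlap]\label{exact}\hfill\\
Let $\frac12\le\theta<2^{-1/2}$ and $A=A(\theta)$. If $\mu_{\theta,A}$ is not regular, then $\theta$ is a root of a polynomial in $\mathcal P_A$.
\end{Proposition}

{\it Proof. } There is a disc around $\theta$ in which no $P\in\mathcal P_A$ has two zeros. Otherwise, take a sequence of polynomials with two zeros tending to $\theta$, and divide each by its lowest term. A subsequence has a fixed pattern of exponents and converges locally uniformly in the unit disc. The limit has a multiple zero at $\theta$, contrary to Proposition \ref{zero}.

As $\mu$ is not regular, Proposition \ref{cluster} applies with some $\alpha<1$. Its clusters have at least $\theta^{-(1-\alpha)\ell}$ elements, since $2^\delta\theta\ge1$. Choose $T\ge2$ with $13/T<(1-\alpha)\log(1/\theta)$. Take $R_0$ from Proposition \ref{dense}, and put $r_\ell=e^{-2R_0\ell}$.

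For a large multiple $\ell$ of $p$, take a cluster in an interval of length $r_\ell$, and regard its elements as polynomials. Their differences $P$ from one fixed element satisfy $\|P\|_{r_\ell}^2\le2\ell$. By Proposition \ref{dense}(i) with $\sigma^2=T$, these differences lie in at most $e^{(2\pi+6)\ell/T}\le e^{13\ell/T}$ cosets of $V(\ell,r_\ell)$. So two of them lie in the same coset, and we obtain a polynomial
\[ P_\ell\in\mathcal P_A\cap V(\ell,r_\ell). \]

By monotonicity, both $P_\ell$ and $P_{\ell+p}$ belong to $V(\ell+p,r_\ell)$, and $r_\ell\le e^{-R_0(\ell+p)}$. By Proposition \ref{dense}(ii) they have a common zero $\eta_\ell$ with $|\eta_\ell-\theta|\le e^{-\ell}$. For large $\ell$, both $\eta_\ell$ and $\eta_{\ell+p}$ are zeros of $P_{\ell+p}$ in our disc, so they are equal. Thus the sequence $\eta_\ell$ is eventually constant. It tends to $\theta$, and therefore $P_\ell(\theta)=0$ for large $\ell$. \hfill$\Box$\medskip

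{\it Proof of Theorem \ref{main}, (i). } Suppose that $\nu$ is not regular. For any $k\ge1$ and any $A$, a dilate of $\mu_{t^k,A}$ is a convolution factor of $\nu$. So none of these measures is regular.

Put $\kappa=\log2/\log\beta>1$, and let $k$ be any integer with $\kappa/2<k\le\kappa$. Then $\theta=t^k$ lies in $[\frac12,2^{-1/2})$, and Proposition \ref{exact} gives $P\in\mathcal P_{A(\theta)}$ with $P(\beta^{-k})=0$. The lowest coefficient of $P$ is $\pm1$, so $\beta$ is an algebraic integer. If $\beta'$ is a conjugate with $|\beta'|\ge\beta$, then $(\beta')^{-k}$ is a nonzero root of $P$ of modulus at most $\theta$. Proposition \ref{zero} yields $(\beta')^k=\beta^k$.

For $\kappa<2$ we can take $k=1$. For $\kappa\ge3$ we can take both $\lfloor\kappa\rfloor-1$ and $\lfloor\kappa\rfloor$. In these cases $\beta'=\beta$. For $2\le\kappa<3$ we take $k=2$, and it remains to exclude that $-\beta$ is a conjugate of $\beta$.

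Suppose it is, and let $A=\{k\,|\,k\equiv0,1\bmod4\}$. If $P\in\mathcal P_A$ vanishes at $t$, it also vanishes at $-t$, so its even and odd parts both vanish at $t$. One of them then gives a nonzero polynomial with coefficients $0,\pm1$ and root $t^4$. This is impossible, since $t^4<\frac12$. So by \eqref{liou} there is an $R$ such that, for large $\ell$, distinct choices of digits have sums more than $e^{-R\ell}$ apart. But $2^{1/2}t\ge1$, so Proposition \ref{cluster} gives exponentially large clusters for $\mu_{t,A}$. This contradiction shows that $\beta$ is a Perron number. \hfill$\Box$\medskip

{\it Proof of (ii). } Taking the mean of $\gamma^n$ gives $\lambda_{\max}\ge2t$. Concatenating words with equal maps gives $\gamma_{nj}\ge N_n^j$, hence $\lambda_{\max}\ge N_n^{1/n}$.

Now suppose $\lambda_{\max}=2t^{a}$ with $a<1$. Since $\gamma_n\ge\lambda_{\max}^n$, inequality \eqref{count} gives intervals of length $2t^n$ and mass at least $t^{an}$. So $\nu$ is not regular, and $\beta$ is Perron by (i). For any $\alpha\in(a,1)$, apply Proposition \ref{cluster} with $\theta=t$ and all digits. If $R$ is large, \eqref{liou} forces all sums in a cluster to coincide. Thus $N_\ell\ge(2t^\alpha)^\ell$ for large $\ell$. Letting $\alpha\to a$, we get $\sup N_n^{1/n}\ge\lambda_{\max}$. \hfill$\Box$

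\section{Continuous densities}
We collect smoothing from many disjoint blocks of digits, following the idea of Varj\'u \cite{Va1} and the variance summation of Kittle and Kogler \cite{KK1}. The new point is to bound the Fourier transform by that of a sum with discrete Gaussian digits. For such digits a correlation inequality lets us multiply the gains of the blocks. Continuous Gaussians were used to relate entropy and Mahler measure in \cite{BV2}.

Let $a_0,a_1,\dots$ be independent with $\PP(a_k=j)=e^{-\pi j^2}/\varrho(\ZZ)$ for $j\in\ZZ$. Put
\[ X_\ell=\sum_{k<\ell}a_k\theta^k,\qquad F(x)=\EE\cos2\pi a_0x . \]
Poisson summation and \eqref{pair} give $F(x)\ge e^{-\pi x^2}$. For $|x|\le\frac12$ we have $\cos\pi x\le e^{-\pi^2x^2/2}$. By periodicity,
\begin{equation}\label{dom}
|\cos\pi x|\le F(x)\le1\quad\mbox{ for all } x .
\end{equation}
So a finite linear combination $Y$ of independent copies of $a_0$ has a nonnegative characteristic function $W_Y(\eta)=\EE e^{2\pi i\eta Y}$. For $r>0$ define
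\begin{equation}\label{psi}
\psi_{Y,r}(\xi)=\frac{\EE\big[\cos(2\pi\xi Y)e^{-\pi Y^2/r^2}\big]}{\EE\big[e^{-\pi Y^2/r^2}\big]}
=\frac{\int W_Y(\eta)e^{-\pi r^2(\eta-\xi)^2}d\eta}{\int W_Y(\eta)e^{-\pi r^2\eta^2}d\eta}\in[0,1].
\end{equation}

The monotonicity in the next proof is due to Regev and Stephens-Davidowitz \cite{RS1}. We repeat the short argument.

\begin{Proposition}[Product inequality]\label{prod}\hfill\\
Let $Y_0,\dots,Y_J$ be linear combinations of disjoint finite sets of independent copies of $a_0$, and $Y=\sum Y_i$. Then $\psi_{Y,\,r\sqrt{J+1}}\le\prod_i\psi_{Y_i,r}$.
\end{Proposition}

{\it Proof. } For a positive definite quadratic form $Q$, let $\EE_Q$ be the expectation on $\ZZ^N$ with weights proportional to $e^{-\pi Q}$. We claim that $\EE_Q\cos2\pi y$ increases with $Q$, for every linear form $y$. Differentiating along $Q+su^2$, we see that it suffices to prove ${\rm Cov}_Q(\cos2\pi y,u^2)\le0$ for linear forms $u$.

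Take independent samples $v,v'$, and put $b=v+v'$, $b'=v-v'$. These vectors are congruent modulo 2. Given their common class, they are independent and identically distributed, because $Q(v)+Q(v')=\frac12(Q(b)+Q(b'))$. Hence
\[ {\rm Cov}_Q(\cos2\pi y,u^2)=-\EE\big[u(b)\sin\pi y(b)\cdot u(b')\sin\pi y(b')\big]\le0 . \]
Now apply the claim to the inequality
\[ \|a\|^2+\frac{Y^2}{(J+1)r^2}\le\|a\|^2+\sum_i\frac{Y_i^2}{r^2}, \]
where $a$ is the vector of all digits. Under the larger form the $Y_i$ are independent and symmetric, so the expectation factors. \hfill$\Box$

\begin{Proposition}[A criterion for continuity]\label{crit}\hfill\\
There is an absolute constant $C_0$ with the following property. Let $K,R$ be integers with $R\ge3$, $K\ge C_0\log R$ and $\theta=t^K\ge\frac12$. If
\begin{equation}\label{hyp}
\PP(|X_\ell|\le\theta^{R\ell})\le\theta^{4\ell}\quad\mbox{ for all large }\ell ,
\end{equation}
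then the Fourier transform of $\nu$ is integrable.
\end{Proposition}

{\it Proof. } Let $W(\xi)=\prod_{k\ge0}F(\xi\theta^k)^K$. After a dilation, the Fourier transform of $\nu$ has modulus $\prod_{k\ge0}|\cos\pi\xi t^k|$. By \eqref{dom} this is at most $\prod_{j<K}W(t^j\xi)^{1/K}$. By H\"older's inequality it suffices to show $\int W<\infty$.

Let $m$ be either the law of $X_\ell$ or the measure $W(\xi)d\xi$. Both have a nonnegative Fourier transform, and so does the function $\max\{0,1-|y|/h\}$. Testing $m$ against translates of this function shows that every interval of length $h$ has mass at most $2m[-h,h]$. Therefore
\begin{equation}\label{doub}
m[-4h,4h]\le16\,m[-h,h],\qquad \int e^{-\pi y^2/h^2}dm(y)\le C\,m[-h,h]
\end{equation}
with an absolute constant $C$.\smallskip

{\bf One block.} Choose an integer $u$ with $\frac14\le\theta^u\le\frac12$. For fixed $\ell$ put
\[ p(s)=\PP(|X_\ell|\le\theta^s),\qquad v_\ell(s)=\log\frac{p(s)}{p(s+u)}\in[0,\log16]. \]
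Let $r=\theta^s$ and $\frac18\le|\xi|r\le\frac14$. On the event $\theta^ur<|X_\ell|\le r$ we have $2\pi|\xi X_\ell|\in[\frac\pi{16},\frac\pi2]$. By \eqref{psi} and \eqref{doub}, $1-\psi_{X_\ell,r}(\xi)$ is at least an absolute multiple of $(p(s)-p(s+u))/p(s)$. Hence, with an absolute constant $c>0$,
\begin{equation}\label{block}
\psi_{X_\ell,\theta^s}(\xi)\le e^{-c\,v_\ell(s)}\quad\mbox{ for }\ \tfrac18\le|\xi|\theta^s\le\tfrac14 .
\end{equation}

{\bf Choice of scales.} The variance of $X_\ell$ is bounded in $\ell$, and each interval of length $\theta^s$ has probability at most $2p(s)$. So $p(s)\ge c'\theta^s$ for $s\ge0$, with $c'>0$ independent of $\ell$. Together with \eqref{hyp} this gives, for all $\ell\ge\ell_0$,
\[ \sum_{s=2\ell}^{R\ell-1}v_\ell(s)\ge u\log\frac{p(2\ell+u)}{p(R\ell)}\ge u\ell\log\frac1\theta\ge\ell\log2 . \]
So the integers of some residue class modulo $\ell$ form a set $S_\ell\subset[2\ell,R\ell)$ with $\sum_{s\in S_\ell}v_\ell(s)\ge\log2$.\smallskip

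{\bf Many blocks.} Let $n$ be large, and let $j$ be the largest integer with $\ell_0R^j\le n$. For $\ell=\ell_0R^i$ with $0\le i<j$, and for $s\in S_\ell$, take the block of positions $k\in[n-s,n-s+\ell)$. These blocks lie in $[0,n)$. They are pairwise disjoint, since the elements of $S_\ell$ are $\ell$ apart and $\ell<n-k<R\ell$ on each block of length $\ell$.

For $N\ge n$, let $Y$ be the sum of $K$ independent copies of $X_N$. Using all blocks in each copy, we obtain $J=K(R-2)j$ partial sums $Y_1,\dots,Y_J$. Let $Y_0$ be the sum of the remaining terms. The sum over the block $(\ell,s)$ is distributed as $\theta^{n-s}X_\ell$. Put $r_n=\theta^n\sqrt{J+1}$. Proposition \ref{prod} with $r=\theta^n$, together with \eqref{block}, gives
\[ \psi_{Y,r_n}(\xi)\le2^{-cKj}\le C'n^{-2}\quad\mbox{ for }\ \tfrac18\le|\xi|\theta^n\le\tfrac14 , \]
if we take $C_0=2/(c\log2)$. Here and below, $C'$ denotes constants independent of $n$ and $N$.\smallskip

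{\bf Summation.} As $N\to\infty$, the function $W_Y$ decreases to $W$. So \eqref{psi} and \eqref{doub} show that, for the same $\xi$,
\[ \int_{|\eta-\xi|\le1/r_n}W\le C'n^{-2}\int_{|\eta|\le1/r_n}W . \]
Let $B_n$ be the integral of $W$ over $|\eta|\le\theta^{-n}/4$. For large $n$ the last integral is at most $B_{n-1}$, since $J\to\infty$. The set $\theta^{1-n}/4<|\eta|\le\theta^{-n}/4$ is covered by $O(\sqrt J)$ of the intervals on the left, and $J=O(\log n)$. Hence
\[ B_n\le\big(1+C'n^{-2}\sqrt{\log n}\,\big)B_{n-1} . \]
So the $B_n$ are bounded, and $W$ is integrable. \hfill$\Box$\medskip

For $M>1$ put $\omega=\omega(M)=\log\big(\varrho(\ZZ)/\varrho(M\ZZ)\big)$. This function is increasing, has positive derivative at $M=1$, and is less than $\log\varrho(\ZZ)<0.1$. So $\omega\ge c_1\min\{1,\log M\}$ with an absolute constant $c_1>0$.\medskip

{\it Proof of Theorem \ref{cont}, (i). } Let
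\[ K=\Big\lfloor\frac{\omega}{5\log\beta}\Big\rfloor,\qquad R=\Big\lfloor\frac{\log M}{\log\beta}\Big\rfloor+4,\qquad\theta=t^K\ge e^{-\omega/5}. \]
The assumption gives $K+1\ge\frac{c_1}{5c_0}\log(2+\log M)$. Also $R\le C(K+1)(2+\log M)$ with an absolute constant $C$. So $K\ge C_0\log R$ if $c_0$ is small enough.

The logarithmic height $\log M(\theta)/\deg\theta$ is $K$ times that of $t$, and $\deg t/K\le\deg\theta\le\deg t$. Thus $M\le M(\theta)\le M^K$. Proposition \ref{mult}, applied to the multiples of the minimal polynomial of $\theta$ in $L_\ell$, gives
\[ \PP(X_\ell=0)\le e^{-\omega\ell}\le\theta^{5\ell}. \]
Outside an event of probability $O(\ell e^{-\pi\ell^2})$, all digits satisfy $|a_k|\le\ell$. Since $\theta^R<M^{-K}$, inequality \eqref{liou} then shows that, for large $\ell$, either $X_\ell=0$ or $|X_\ell|>\theta^{R\ell}$. So \eqref{hyp} holds, and Proposition \ref{crit} applies. \hfill$\Box$\medskip

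{\it Proof of (ii). } Let $K=\lfloor\omega/(6\log\beta)\rfloor$. For $\beta$ near 1 we have $K\ge1$, and $\theta=t^K$ lies in $[e^{-\omega/6},e^{-\omega/12}]$. Choose $T\ge2$ with $6/T^2\le\omega/6$. Then choose an integer $R\ge3$ with $\theta^R\le e^{-R_0}$ for all $\theta$ in this interval, where $R_0$ comes from Proposition \ref{dense}. Both $T$ and $R$ depend only on $M$. So $K\ge C_0\log R$ for $\beta<\beta_0(M)$.

Put $r=\theta^{R\ell}$ and $V=V(\ell,r)$. If $V\ne\{0\}$, its greatest common divisor $H$ has a root $\eta$ within $e^{-\ell}$ of $\theta$. One of the $K$-th roots of $1/\eta$ is then within $O(e^{-\ell})$ of $\beta$. It is a root of the reversal of $H(x^K)$, so its Mahler measure is at most $M(H)$. Our assumption on $\beta$ therefore gives $M(H)\ge M$ for large $\ell$.

By Proposition \ref{mult}, $\varrho(V)\le\varrho(M\ZZ)^\ell$ for the norm $\|\cdot\|$, and hence also for $\|\cdot\|_r$. This is trivial when $V=\{0\}$. Now \eqref{split} and Proposition \ref{dense}(i) with $\sigma=1$ yield
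\[ \PP(|X_\ell|\le r)\le\frac{e^\pi}{\varrho(\ZZ)^\ell}\sum_{P\in L_\ell}e^{-\pi\|P\|_r^2}\le e^\pi e^{-\omega\ell}e^{6\ell/T^2}\le e^\pi\theta^{5\ell}. \]
So \eqref{hyp} holds again.

If Lehmer's conjecture holds with constant $M$, then the algebraic numbers of Mahler measure less than $M$ are zero and the roots of unity. No $\beta>1$ is a limit of these, which proves the last assertion. \hfill$\Box$\medskip

{\it Remark.} The blocks in Proposition \ref{crit} gain only a power of $n$ at scale $\theta^n$, with an exponent of order $K/\log R$. Summability requires this exponent to be large, and this confines Theorem \ref{cont} to a neighborhood of 1. For the remaining non-Perron parameters, the factor $|I|^{-\varepsilon}$ in Theorem \ref{main} is what separates our result from Bandt's conjecture.

\end{document}
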